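\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[ruled,lined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{setup}{Problem Setting}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Relative-Error Guarantees for Log-Concave Optimal Transport\\
via Multiscale Posterior Couplings}
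\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of quadratic optimal transport between two log-concave
measures on $\R^d$, such as the uniform measures on two convex bodies. We
couple the measures by adding Gaussian noise and removing it in stages, matching
the two posterior distributions optimally at each stage. When the noise levels
are widely spaced and randomly shifted, this coupling costs at most
$1+\varepsilon$ times the optimum, in every dimension and with no smoothness or
strong convexity assumption. An inexact variant can be implemented by Monte
Carlo sampling. For each fixed $\varepsilon$, it transports a given sample and
estimates the Wasserstein distance with relative error $\varepsilon$, in time
polynomial in $d$ and in the ratio of the radius of the supports to the
distance.
\end{abstract}

\section{Introduction}

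The quadratic Wasserstein distance $W_2(\mu,\nu)$ is the smallest root mean
square displacement of a coupling of $\mu$ and $\nu$. The distance and the
couplings that attain it are standard tools in analysis, statistics and machine
learning; see \cite{villani,peyre,chewi} for background. Many of these
applications involve continuous distributions in high dimension.

The usual way to compute the distance is to replace both measures by point
clouds and solve a finite problem, for instance by Sinkhorn's algorithm
\cite{cuturi,awr}. This needs exponentially many points in the dimension $d$,
and for general distributions no estimator based on independent samples avoids
that cost \cite{nwr}. Known remedies assume further structure, such as a high
degree of smoothness \cite{vacher} or local dependence between coordinates
\cite{khoo}. Volumes behave differently. Given a membership oracle, the volume
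of any convex body can be approximated to small relative error in randomized
polynomial time \cite{dfk}.

Beigi, Etesami, Mahmoody and Najafi \cite{beigi} asked how to transport a given
sample of one $d$-dimensional distribution to another, at small or optimal cost,
in time polynomial in $d$. For a product source, their algorithm approaches the
cost of the Knothe--Rosenblatt map, which need not be within a constant factor
of the optimum. Other high-dimensional couplings come from running the
stochastic localization processes of two measures jointly \cite{emz,axy,kl}.
They give useful upper bounds on $W_2$, and one construction in \cite{axy} is
optimal for Gaussians. We know of no published algorithm that approaches the
optimal cost for two general convex bodies in time subexponential in $d$.

Let us now state the problem. Let $\mu,\nu$ be log-concave and supported in the
unit ball, and write $\W=W_2(\mu,\nu)$. Given $X_0\sim\mu$, we want to compute a
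point $\wh Y$ such that, for some $Y\sim\nu$ on the same probability space,
\begin{equation}\label{eq:goal}
 (\E|Y-X_0|^2)^{1/2}\le(1+\varepsilon)\W+\delta,\qquad
 (\E|\wh Y-Y|^2)^{1/2}\le\varepsilon\W+\delta.
\end{equation}
For fixed $\varepsilon$, the running time should be polynomial in $d/\delta$.
The error is then purely relative whenever $\W$ is at least inverse polynomial
in $d$. This is much stronger than an error proportional to the spread of the
measures. For example, stretching one side of a cube by a factor of two moves
its uniform measure by a squared distance that is only a fraction $4/d$ of its
variance. We solve problem \eqref{eq:goal} for all log-concave $\mu$ and $\nu$.

\subsection{Contributions}

Section~\ref{sec:background} collects facts about Brenier maps and Gaussian
smoothing. Section~\ref{sec:exact} introduces an exact multiscale coupling and
bounds its cost. Section~\ref{sec:approx} treats an approximate version and its
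implementation. Our contributions are as follows.
\begin{enumerate}
\item Lemma~\ref{lem:tail} is a dimension-free estimate on the extreme
 eigenvalues of the Jacobian of a Brenier map. Its right-hand side is the rate
 at which the heat flow contracts $W_2^2$, so it can be summed over all noise
 levels without loss.
\item Theorem~\ref{thm:exact} is our main structural result. The coupling of
 Algorithm~\ref{alg:exact} uses only Brenier maps between measures of condition
 number $K$. Its squared cost is within a factor $1+O((\log K)^{-1/8})$ of the
 optimum.
\item Theorem~\ref{thm:inexact} shows that these maps may be computed with a
 constant relative error. The number of scales does not amplify this error.
\item Theorem~\ref{thm:main} achieves \eqref{eq:goal} in time
 $(d/\delta)^{C_\varepsilon}$. Corollary~\ref{cor:bodies} deduces a
 polynomial-time approximation scheme for the Wasserstein distance between two
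 convex bodies given by membership oracles.
\end{enumerate}

\section{Background and Notation}\label{sec:background}

We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms,
$\|X\|=(\E|X|^2)^{1/2}$, and $\Sym M=(M+M^\top)/2$. The letter $C$ denotes
universal constants. Scalar functions act on symmetric matrices through their
eigenvalues. We set
\[
 g(t)=t+t^{-1}-2,\qquad \omega(t)=t-1-\log t .
\]
Throughout, $\mu$ and $\nu$ are log-concave probability measures on the unit
ball of $\R^d$. Other radii are handled by scaling.

\subsection{Brenier Maps between Regular Measures}

Call a pair of probability densities $p=e^{-V}$, $q=e^{-U}$
\emph{$(\alpha,\beta)$-regular} if $V,U$ are smooth and
$\alpha I\preceq\nabla^2V,\nabla^2U\preceq\beta I$, with $\alpha>0$. The optimal
coupling of such a pair is given by the Brenier map $T=\nabla f$, with $f$
convex \cite{brenier}. This map is a smooth diffeomorphism \cite{cf}, and
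$T^{-1}$ is the Brenier map from $q$ to $p$. We write
\[
 \xi=T-\mathrm{id},\qquad A=\nabla T,\qquad R=A^{-1},\qquad
 J(p,q)=\E_p\tr g(A).
\]
Note that $J(p,q)=J(q,p)$. By Caffarelli's theorem \cite{caffarelli}, the
eigenvalues of $A$ lie in $[\sqrt{\alpha/\beta},\sqrt{\beta/\alpha}]$. The
Poincar\'e inequality $\Var_p\phi\le\alpha^{-1}\E_p|\nabla\phi|^2$ holds by
\cite{bl}; for vector fields, $\Var$ is the trace of the covariance.

For a matrix field $M$, let $\nabla^*_pM=M\nabla V-\operatorname{div}M$, with the
divergence taken row by row. For fields $M,\phi$ in $H^1(p)$, integration by
parts gives $\E_p\ip{M}{\nabla\phi}=\E_p\ip{\nabla_p^*M}{\phi}$ and
\begin{equation}\label{eq:bochner}
 \E_p\big(\ip{\phi}{\nabla V}-\operatorname{div}\phi\big)^2
 =\E_p\tr\big((\nabla\phi)^2\big)+\E_p\ip{\nabla^2V\,\phi}{\phi}.
\end{equation}
Integrating $\phi\circ T^{-1}$ by parts under $q$ gives
\begin{equation}\label{eq:piola}
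 \E_p\ip{\nabla U(T)}{\phi}=\E_p\ip{R}{\nabla\phi},
 \qquad\text{that is,}\qquad \nabla U(T)-\nabla V=\nabla_p^*(R-I).
\end{equation}

\subsection{Gaussian Smoothing and Posteriors}

Let $X_s=X_0+B_s$, where $X_0\sim\mu$ and $B$ is an independent Brownian motion.
Let $\mu_s=e^{-V_s}$ be the law of $X_s$. Define $Y_s$ and $\nu_s=e^{-U_s}$ in
the same way from $\nu$. The law of $X_0$ given $X_s=z$ is the posterior
\[
 \mu^{z,s}(dx)\propto\exp(-|x-z|^2/(2s))\,\mu(dx).
\]
Its mean is $z-s\nabla V_s(z)$ and its covariance is $sI-s^2\nabla^2V_s(z)$. For
$s<\tau$ and $u=\tau-s$, the law of $X_s$ given $X_\tau=z$ is
\begin{equation}\label{eq:bridge}
 \mu_{s|\tau}^{z}(dx)\propto\exp\big(-V_s(x)-|x-z|^2/(2u)\big)\,dx,
 \qquad\text{with mean } z-u\nabla V_\tau(z).
\end{equation}
We use the same notation for $\nu$. The next lemma is proved in
Appendix~\ref{app:heat}. Its second part is the dissipation formula of Bolley,
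Gentil and Guillin \cite{bgg}, in the case of the heat flow.

\begin{lemma}\label{lem:heat}
For every $s>0$, the pair $(\mu_s,\nu_s)$ is $(\alpha,1/s)$-regular for some
$\alpha>0$, and $\alpha=1/(2s)$ is admissible if $s\ge2$. Moreover,
$w(s)=W_2^2(\mu_s,\nu_s)$ is at most $\W^2$, is locally absolutely continuous on
$(0,\infty)$, and satisfies $-w'(s)=J(s):=J(\mu_s,\nu_s)$ almost everywhere.
\end{lemma}

It follows that $(\mu^z_{s|\tau},\nu^{z'}_{s|\tau})$ is
$(1/u,\,1/u+1/s)$-regular for all $z,z'$. Its condition number is $\tau/s$,
whatever the shapes of $\mu$ and $\nu$.

\section{Multiscale Coupling Scheme}\label{sec:exact}

This section defines the coupling (Algorithm~\ref{alg:exact}) and bounds its
cost (Theorem~\ref{thm:exact}). We begin with the regularity estimate on which
the analysis rests. For $\Lambda\ge4$, fix a smooth, non-decreasing,
$1$-Lipschitz function $\psi_\Lambda$ that vanishes on $(0,\Lambda]$ and
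satisfies $\psi_\Lambda(t)\ge t-2\Lambda$. Put
$\chi_\Lambda(t)=t-\psi_\Lambda(t)$.

\begin{lemma}\label{lem:tail}
Let $(p,q)$ be $(\alpha,\beta)$-regular and let $\Lambda\ge4$. Then
$\E_p|\nabla A|^2\le\beta^3d/\alpha^2$, and
\[
 \E_p|\chi_\Lambda(R)-I|^2\le2\Lambda\,J(p,q),\qquad
 \E_p|\nabla_p^*\psi_\Lambda(R)|^2\le\frac{16\beta}{\Lambda}\,J(p,q).
\]
\end{lemma}

The proof, in Appendix~\ref{app:tail}, differentiates the Monge--Amp\`ere
equation twice and integrates by parts, as in Kolesnikov's Sobolev estimates
\cite{kolesnikov}. What matters here is that the last two bounds involve
neither $\alpha$ nor $d$.

We now describe the coupling. It moves from high noise to low noise, and at each
step it transports the posterior of $\mu$ optimally to the posterior of $\nu$.
Some optimality is lost at each noise level where the coupling commits to a
choice. We therefore shift the levels at random, as is done with grids in
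geometric approximation schemes \cite{hm}.

\begin{algorithm}[ht]
\caption{Exact Multiscale Coupling}\label{alg:exact}
\KwIn{a sample $X_0\sim\mu$, a ratio $K\ge16$ and a number of stages $N$.}
\begin{enumerate}
\item Draw $\theta$ uniformly from $[0,1]$. Set $\tau_j=2K^{\theta-j}$ and
 $X^j=X_0+B_{\tau_j}$.
\item $Y^0\leftarrow T_{-1}(X^0)$, where $T_{-1}$ is the Brenier map from
 $\mu_{\tau_0}$ to $\nu_{\tau_0}$.
\item For $j=0,\dots,N-1$ do
 \begin{enumerate}
 \item $T_j\leftarrow$ the Brenier map from $\mu^{X^j}_{\tau_{j+1}|\tau_j}$ to
  $\nu^{Y^j}_{\tau_{j+1}|\tau_j}$;
 \item $Y^{j+1}\leftarrow T_j(X^{j+1})$.
 \end{enumerate}
\item Return $Y\sim\nu^{Y^N,\tau_N}$.
\end{enumerate}
\end{algorithm}

By the Markov property, given $\theta$ the sequence $(Y^j)$ has the law of
$(Y_{\tau_j})$. Hence $Y\sim\nu$. Put $u_j=(K-1)\tau_{j+1}$ for $j\ge-1$. Every
$T_j$, including $T_{-1}$, is the Brenier map of a $(1/u_j,K/u_j)$-regular pair.

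\begin{theorem}\label{thm:exact}
If $\log K\ge4^8$, then for every $N\ge0$ it holds that
\[
 \E|Y^N-X^N|^2\le\big(1+C(\log K)^{-1/8}\big)\,\W^2 .
\]
Moreover, $\|Y-X_0\|\le\|Y^N-X^N\|+2(2dK^{1-N})^{1/2}$.
\end{theorem}

The proof compares the rate at which the coupling accumulates cost with the
rate $J(s)$. Fix $\theta$, and define $X^j,Y^j$ for all $j\ge0$. Let
$\cF_j=\sigma(X^0,\dots,X^j)$ and
\[
 \Delta_j=Y^j-X^j,\quad \cC_j=\E|\Delta_j|^2,\quad c_j=\cC_{j+1}-\cC_j,\quad
 I_j=\E\ip{\Delta_j}{\nabla V_{\tau_j}(X^j)-\nabla U_{\tau_j}(Y^j)}.
\]
Also let $c_{-1}=\cC_0=w(\tau_0)$. For $s\in[\tau_{j+1},\tau_j)$, put
$u=\tau_j-s$. Let $\wt T$ be the Brenier map from $\wt p=\mu^{X^j}_{s|\tau_j}$ to
$\wt q=\nu^{Y^j}_{s|\tau_j}$, and define
\begin{gather*}
 \wt Y=\wt T(X_s),\qquad \wt\xi=\wt Y-X_s,\qquad \wt A=\nabla\wt T(X_s),\\
 \wt J(s)=\E\tr g(\wt A),\qquad
 \Gamma(s)=u^{-1}\,\E\ip{\wt\xi}{\wt\xi-\Delta_j}.
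\end{gather*}
The following lemma, proved in Appendix~\ref{app:cost}, expresses the cost of a
stage through these quantities.

\begin{lemma}\label{lem:cost}
For all $j\ge0$ and $s\in[\tau_{j+1},\tau_j)$, we have $\Gamma(s)\ge0$ and
\[
 c_j=\int_{\tau_{j+1}}^{\tau_j}(\wt J+2\Gamma),\qquad
 \E|\wt\xi-\Delta_j|^2\le c_j,\qquad
 \E\tr g\big(\nabla T_{j-1}(X^j)\big)\le I_j\le\frac{c_j}{2u_j}.
\]
\end{lemma}

The central step is the next proposition, proved in Appendix~\ref{app:compare}.
Its error terms involve
\[
 \mathsf k(\rho)=\frac{\rho^{1/4}}{\sqrt{\rho-1}},\qquad
 \kappa_j=\sqrt{c_j}+\sum_{i=0}^jK^{(i-j)/4}\sqrt{c_{i-1}} .
\]

\begin{proposition}\label{prop:compare}
Let $\varepsilon\in(0,1]$, $M\ge8$, $j\ge0$ and $s\in(\tau_{j+1},\tau_j)$. Then
\[
 \wt J(s)+2\Gamma(s)\le(1+\varepsilon)J(s)
 +\frac{80M}{\varepsilon}\,\kappa_j\,\mathsf k\Big(\frac{\tau_j}s\Big)\sqrt{\frac{J(s)}s}
 +22\sqrt{\frac{c_j\wt J(s)}{Ms}} .
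\]
\end{proposition}

Theorem~\ref{thm:exact} follows by integrating this bound over $s$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $\varepsilon=(\log K)^{-1/8}\le1/4$ and $M_0=(63/\varepsilon)^2$. Apply
Proposition~\ref{prop:compare} with $M=M_0(\tau_j/s)^{1/8}$, and integrate over
$(\tau_{j+1},\tau_j)$. We have $\int\wt J\le c_j$ and $\int ds/(Ms)\le8/M_0$. By
Cauchy--Schwarz, the last term contributes at most
$22c_j\sqrt{8/M_0}\le\varepsilon c_j$.

Let $\mathsf k_1(\rho)=\rho^{1/8}\mathsf k(\rho)$. The integral
$\int_1^\infty\mathsf k_1(\rho)\,d\rho/\rho$ is the beta integral
$\mathrm B(\frac12,\frac18)<10$. Another use of Cauchy--Schwarz gives
\[
 (1-\varepsilon)c_j\le(1+\varepsilon)\int_{\tau_{j+1}}^{\tau_j}J
 +\frac{80M_0}{\varepsilon}\kappa_j\sqrt{10\,\Xi_j},\qquad
 \Xi_j=\int_{\tau_{j+1}}^{\tau_j}J(s)\,\mathsf k_1(\tau_j/s)\,ds .
\]
Since $K^{-1/4}\le1/2$, Young's convolution inequality gives
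$\sum_{j<N}\kappa_j^2\le9\,\cC_N$. By Lemma~\ref{lem:heat},
$c_{-1}+\int_{\tau_N}^{\tau_0}J\le\W^2$. Summing over $j$ and writing
$\Xi=\sum_j\Xi_j$, we obtain
\[
 (1-\varepsilon)\cC_N\le(1+\varepsilon)\W^2+\frac{240M_0}{\varepsilon}\sqrt{10\,\cC_N\Xi}
 \le(1+\varepsilon)\W^2+\varepsilon\,\cC_N+C\varepsilon^{-7}\Xi .
\]
Now average over $\theta$. For fixed $s$, the sum
$\sum_j\mathbf 1\{\tau_{j+1}<s<\tau_j\}\mathsf k_1(\tau_j/s)$ has mean at most
$(\log K)^{-1}\int_1^K\mathsf k_1(\rho)\,d\rho/\rho\le10\varepsilon^8$. As
$\int_0^\infty J\le\W^2$, the mean of $\Xi$ is at most $10\varepsilon^8\W^2$.
This proves the first claim. The second holds because, given $\theta$, both
$X^N-X_0$ and $Y^N-Y$ have law $\mathcal N(0,\tau_NI)$.
\end{proof}

\section{Approximate Multiscale Coupling Scheme}\label{sec:approx}

We now allow the maps $T_j$ to be evaluated inexactly. As in the work of Chizat
and Va\v{s}kevi\v{c}ius on entropic barycenters of point clouds \cite{cv}, we
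first isolate an oracle whose errors do not accumulate. We then implement it,
in Section~\ref{sec:implement}, by sampling rather than on a grid.

\begin{definition}[Approximate Brenier Oracle]\label{def:oracle}
A $(\gamma,\zeta)$-approximate Brenier oracle takes a $(1/u,K/u)$-regular pair
$(p,q)$ and a sample $X\sim p$. Using fresh randomness, it returns
$T(X)+e_1+e_2$, where
\begin{enumerate}
\item $\E e_1=0$ and $\E|e_1|^2\le\gamma^2u\,\E_p|A-I|^2$;
\item $\E|e_2|^2\le\zeta^2u$.
\end{enumerate}
\end{definition}

\begin{algorithm}[ht]
\caption{Approximate Multiscale Coupling}\label{alg:inexact}
\KwIn{a sample $X_0\sim\mu$, parameters $K,N$, and an oracle as in
Definition~\ref{def:oracle}.}
\begin{enumerate}
\item Generate $\tau_j$ and $X^j$ as in Algorithm~\ref{alg:exact}.
\item $\wh Y^0\leftarrow\mathrm{Oracle}(\mu_{\tau_0},\nu_{\tau_0},X^0)$.
\item For $j=0,\dots,N-1$ do\quad
 $\wh Y^{j+1}\leftarrow\mathrm{Oracle}\big(\mu^{X^j}_{\tau_{j+1}|\tau_j},
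 \nu^{\wh Y^j}_{\tau_{j+1}|\tau_j},X^{j+1}\big)$.
\item Return the projection $\wh Y$ of $\wh Y^N$ onto the unit ball.
\end{enumerate}
\end{algorithm}

In the next theorem, proved in Appendix~\ref{app:inexact}, the coefficient of
$\gamma$ is bounded independently of $N$. This will let us take $\gamma$ to be a
constant.

\begin{theorem}\label{thm:inexact}
Run Algorithms~\ref{alg:exact} and~\ref{alg:inexact} with the same $\theta$,
$X_0$ and $B$. If $\gamma^2\le1/(2K)$, then
\[
 \|\wh Y^N-Y^N\|\le2K\big(\gamma\,\|Y^{N+1}-X^{N+1}\|+(N+1)\zeta\big).
\]
\end{theorem}

\subsection{Implementing the Approximate Brenier Oracle}\label{sec:implement}

After rescaling, we may assume that $(p,q)$ is $(1,K)$-regular. When the target
is log-concave, the Brenier map solves a convex problem involving a
log-determinant \cite{lr,mesa}. We use the following smooth version. Let $\ell$
be the $C^2$ function that equals $-\log$ on $[K^{-1/2},K^{1/2}]$ and is
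quadratic on either side. Thus $1/K\le\ell''\le K$. For $\phi\in H^1(p;\R^d)$,
define
\[
 F(\phi)=\E_p\big[U(X+\phi(X))+\tr\ell(I+\Sym\nabla\phi(X))\big].
\]
By \eqref{eq:piola}, the derivative of $F$ vanishes at $\xi=T-\mathrm{id}$.

We minimize $F$ by a damped iteration whose steps are conditional expectations.
Fix $h\in(0,1]$, and let $Z=X+\sqrt h\,G$ with $X\sim p$ and
$G\sim\mathcal N(0,I)$ independent. Define
\[
 \sS v(x)=\E[v(Z)\mid X=x],\quad \sS^*\phi(z)=\E[\phi(X)\mid Z=z],\quad
 \mathsf H=I+h^{-1}(I-\sS^*\sS).
\]
Then $\nabla\sS v(x)=h^{-1/2}\E[v(Z)G^\top\mid X=x]$. The inverse
$\mathsf H^{-1}=\sum_{n\ge0}h(1+h)^{-n-1}(\sS^*\sS)^n$ is a Markov operator. The
$L^2$ gradient of $v\mapsto F(\sS v)$ is
\[
 \mathsf g(v)(z)=\E\big[\nabla U(X+\sS v(X))
 +h^{-1/2}\ell'(I+\Sym\nabla\sS v(X))\,G\;\big|\;Z=z\big].
\]
Start from the constant field $\xi_0=\E_p\xi$, which is the difference of the
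means of $q$ and $p$, and iterate
\begin{equation}\label{eq:iteration}
 v_k=\sS^*\xi_k,\qquad
 \xi_{k+1}=\sS\big(v_k-K^{-1}\mathsf H^{-1}\mathsf g(v_k)\big).
\end{equation}

\begin{lemma}\label{lem:iteration}
For every $k\ge0$, the iterates \eqref{eq:iteration} satisfy
\[
 \|\xi_k-\xi\|^2_{H^1(p)}\le2e^{-k/(8K^2)}\,\E_p|A-I|^2+80K^7d^2h .
\]
\end{lemma}

The proof is in Appendix~\ref{app:iteration}. The number of iterations needed
does not depend on $d$. Hence $\xi_k$ can be evaluated at a point by a nested
Monte Carlo computation of constant depth. We use the following access model.

\begin{setup}\label{setup}
The measures $\mu,\nu$ are log-concave and supported in the unit ball. For any
$z$ and $s$, we can sample from $\mu^{z,s}$ and $\nu^{z,s}$ at unit cost; this
is the restricted Gaussian oracle of \cite{lst}. Real arithmetic and random
numbers have unit cost, and diagonalizing a symmetric matrix costs
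$\mathrm{poly}(d)$.
\end{setup}

We can now state our main algorithmic result. It is proved, together with its
corollary, in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
Consider Problem Setting~\ref{setup}, and let
$\varepsilon,\gamma,\delta\in(0,1/2]$. Algorithm~\ref{alg:inexact} can be
implemented in expected time
\[
 (d/\delta)^{C_\varepsilon\log^2(1/\gamma)},\qquad
 C_\varepsilon=\exp(C\varepsilon^{-8}),
\]
so that, for some $Y\sim\nu$ on the same probability space,
\[
 \|Y-X_0\|\le(1+\varepsilon)\W+\delta,\qquad
 \|\wh Y-Y\|\le\gamma\W+\delta .
\]
\end{theorem}

The choice $\gamma=\varepsilon$ gives \eqref{eq:goal} in polynomial time. The
choice $\gamma=\delta$ brings the law of $\wh Y$ within distance $3\delta$ of
$\nu$, in quasi-polynomial time.

\begin{corollary}\label{cor:bodies}
In Problem Setting~\ref{setup}, one can compute $\wh\W$ such that
$|\wh\W-\W|\le\varepsilon\W+\delta$ with probability at least $3/4$, in time
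$(d/\delta)^{\exp(C\varepsilon^{-8})}$. Suppose instead that $\mu,\nu$ are uniform
on convex bodies in the unit ball, each given by a membership oracle and a ball
of radius $r$ that it contains. Then the same guarantee holds in time
$(d/(r\delta))^{\exp(C\varepsilon^{-8})}$.
\end{corollary}

\section{Conclusion}

We showed that quadratic transport between log-concave measures reduces, with a
dimension-free loss $1+\varepsilon$, to a sequence of well-conditioned problems
between Gaussian posteriors. This gives polynomial-time algorithms with
relative-error guarantees, both for the distance and for transporting a sample.

The result has three limitations. The exponent of the running time is far too
large for practical use, and we do not know whether time polynomial in
$1/\varepsilon$ is possible. The law of the output is close to $\nu$ in $W_2$
but is not exactly $\nu$. Finally, we compute a nearly optimal coupling, and we
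make no claim that it is close to the Brenier map from $\mu$ to $\nu$.

\appendix

\section{Proof of Lemma~\ref{lem:heat}}\label{app:heat}

We have $\nabla^2V_s(z)=I/s-\Cov(\mu^{z,s})/s^2\preceq I/s$. The covariance is at
most $I$, which gives the claim for $s\ge2$.

For general $s$, each one-dimensional marginal of $\mu^{z,s}$ is
$1/s$-strongly log-concave \cite{bl} and supported in $[-1,1]$. By
\cite{caffarelli}, it is the law of $m(\sqrt s\,G)$, where $G$ is a standard
normal variable, $0\le m'\le1$ and $\int m'\le2$. The Gaussian Poincar\'e
inequality bounds its variance by
$s\,\E m'(\sqrt s\,G)\le s\,\mathbf P(|\sqrt s\,G|\le1)<s$. This bound is uniform
in $z$ and in the direction, so $\alpha>0$ exists. The same applies to $U_s$.

Adding the same noise to both sides of a coupling shows that $w(s)\le\W^2$. The
curves $\mu_s,\nu_s$ solve continuity equations with velocity fields
$\frac12\nabla V_s$ and $\frac12\nabla U_s$. These fields are Lipschitz and square
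integrable, locally uniformly in $s$. By \cite[Theorem 23.9]{villani}, $w$ is
then locally absolutely continuous, with
$-w'(s)=\E\ip{\xi}{\nabla V_s-\nabla U_s(T)}$ almost everywhere. By
\eqref{eq:piola}, this equals $\E\tr(A-I)-\E\tr(I-R)=J(s)$.\qed

\section{Proof of Lemma~\ref{lem:tail}}\label{app:tail}

\paragraph{An integral inequality.}
Let $L\phi=\tr(R\nabla^2\phi)-\ip{\nabla U(T)}{\nabla\phi}$ for scalar $\phi$. By
\eqref{eq:piola}, $\E_p[\phi'L\phi]=-\E_p\ip{R\nabla\phi}{\nabla\phi'}$ for
compactly supported $\phi'$. Differentiating $\log\det A=U(T)-V$ twice gives,
entry by entry,
\[
 LA=Q+A\,\nabla^2U(T)\,A-\nabla^2V,\qquad
 Q_{ab}=\tr(R\,\partial_aA\,R\,\partial_bA).
\]
The third derivatives $f_{abc}$ are symmetric in their indices, so
$\sum_{k,l}R_{kl}\,\partial_kA\,R\,\partial_lA=Q$. The rule for differentiating an
inverse therefore gives
\begin{equation}\label{eq:LR}
 LR=-R(LA)R+2RQR=RQR+R\,\nabla^2V\,R-\nabla^2U(T).
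\end{equation}

At a given point, choose an orthonormal basis in which
$R=\mathrm{diag}(r_1,\dots,r_d)$. For a smooth function $\eta$, let $\eta[r,r']$ be
its divided difference. By \cite[Theorem V.3.3]{bhatia},
\begin{equation}\label{eq:dk}
 \partial_l\,\eta(R)_{ik}=\eta[r_i,r_k]\,\partial_lR_{ik}
 =-\eta[r_i,r_k]\,r_ir_kf_{ikl}.
\end{equation}
Let $\eta\ge0$ be non-decreasing, and let $0\le m\le1$ be a smooth compactly
supported cutoff. Pair \eqref{eq:LR} with $m^2\eta(R)$ and integrate by parts.
The term in which the derivative falls on $\eta(R)$ is
$-\E_p\,m^2\sum_{i,k,l}r_l\,\eta[r_i,r_k](\partial_lR_{ik})^2\le0$. Hence
\[
 \E_p\,m^2\ip{\eta(R)}{RQR+R\nabla^2VR}
 \le\beta\,\E_p\tr\eta(R)+C'\sup|\nabla m|\,\big(\E_p\,m^2|\nabla A|^2\big)^{1/2},
\]
where $C'$ does not depend on $m$. Note that
$\ip{\eta(R)}{RQR}=\sum_{i,k,l}\eta(r_i)r_i^2r_kr_lf_{ikl}^2$. For $\eta=1$ this is
at least $(\alpha/\beta)^2|\nabla A|^2$. Let $m\uparrow1$ with
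$\sup|\nabla m|\to0$. We first obtain $\E_p|\nabla A|^2\le\beta^3d/\alpha^2$, and
then, for every $\eta$ as above,
\begin{equation}\label{eq:tested}
 \E_p\sum_{i,k,l}\eta(r_i)r_i^2r_kr_lf_{ikl}^2+\E_p\ip{\nabla^2V}{\eta(R)R^2}
 \le\beta\,\E_p\tr\eta(R).
\end{equation}

\paragraph{The divergence of the tail.}
Write $\psi=\psi_\Lambda$. Choose $\eta$ equal to $0$ on $(0,\Lambda/2]$ and to $1$
on $[\Lambda,\infty)$. Apply \eqref{eq:bochner} to each row of $\psi(R)$ and use
\eqref{eq:dk}:
\[
 \E_p|\nabla_p^*\psi(R)|^2
 =\E_p\sum_{i,k,l}\psi[r_i,r_k]\,\psi[r_i,r_l]\,r_i^2r_kr_lf_{ikl}^2
 +\E_p\ip{\nabla^2V}{\psi(R)^2}.
\]
The divided differences of $\psi$ lie in $[0,1]$. If $r_i<\Lambda$, then
$\psi[r_i,r_k]\ne0$ only when $r_k>\Lambda>r_i$. In all cases,
\[
 \psi[r_i,r_k]\,\psi[r_i,r_l]\,r_i\le\eta(r_i)r_i+\eta(r_k)r_k .
\]
Also $\psi(r)^2\le\eta(r)r^2$. The symmetry of $f_{ikl}$ and \eqref{eq:tested} now
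give $\E_p|\nabla_p^*\psi(R)|^2\le2\beta\,\E_p\tr\eta(R)$. For $r\ge\Lambda/2\ge2$
we have $g(r)\ge r/4\ge\Lambda/8$. Thus $\eta\le8g/\Lambda$, which proves the bound
on $\nabla_p^*\psi(R)$.

\paragraph{The bounded part.}
The number $\chi=\chi_\Lambda(r)$ is at most $2\Lambda$ and lies between $1$ and
$r$. Hence $(\chi-1)^2=\chi g(\chi)\le2\Lambda g(r)$.\qed

\section{Proof of Lemma~\ref{lem:cost}}\label{app:cost}

Write $\tau=\tau_j$ and $a=\nabla U_\tau(Y^j)-\nabla V_\tau(X^j)$. By
\eqref{eq:bridge}, $\E[\wt\xi\mid\cF_j]=\Delta_j-ua$. Therefore
\begin{equation}\label{eq:gamma}
 \Gamma(s)=u^{-1}\E|\wt\xi-\Delta_j|^2+I_j,\qquad
 \E|\wt\xi|^2=\cC_j+2uI_j+\E|\wt\xi-\Delta_j|^2 .
\end{equation}
Integration by parts under $\wt p$ and under $\wt q$ gives
\begin{equation}\label{eq:localibp}
\begin{aligned}
 \E\ip{\wt\xi}{\nabla V_s(X_s)}&=\E\tr(\wt A-I)+u^{-1}\E\ip{\wt\xi}{X^j-X_s},\\
 -\E\ip{\wt\xi}{\nabla U_s(\wt Y)}&=\E\tr(\wt A^{-1}-I)-u^{-1}\E\ip{\wt\xi}{Y^j-\wt Y}.
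\end{aligned}
\end{equation}
Since $(X^j-X_s)-(Y^j-\wt Y)=\wt\xi-\Delta_j$, the right-hand sides sum to
$\wt J(s)+\Gamma(s)$. Taking $s=\tau_{j+1}$ gives
$I_{j+1}=\wt J(\tau_{j+1})+\Gamma(\tau_{j+1})$. Also $I_0=J(\tau_0)\ge0$. By
\eqref{eq:gamma} and induction on $j$, all $I_j$ and $\Gamma(s)$ are non-negative,
and $I_j\ge\E\tr g(\nabla T_{j-1}(X^j))$.

Next, condition on $\cF_j$. By the Brownian bridge formula, $\wt p$ is the law of
\[
 \frac u\tau\big(X'+\sqrt t\,G\big)+\frac s\tau X^j,\qquad
 X'\sim\mu^{X^j,\tau},\qquad t=\frac{s\tau}{u},
\]
and similarly for $\wt q$. Let $w^\circ(t)$ be the squared distance between the
centered versions of $\mu^{X^j,\tau}*\mathcal N(0,tI)$ and
$\nu^{Y^j,\tau}*\mathcal N(0,tI)$. Then
\[
 W_2^2(\wt p,\wt q)=|\Delta_j-ua|^2+(u/\tau)^2w^\circ(t).
\]
Lemma~\ref{lem:heat} applies to the two posteriors. The quantity $J$ is invariant
under translations and common dilations, and $dt/ds=(\tau/u)^2$. Hence
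\begin{align*}
 -\frac{d}{ds}W_2^2(\wt p,\wt q)
 &=J(\wt p,\wt q)+\frac2u\Big[(u/\tau)^2w^\circ(t)-u\ip{\Delta_j-ua}{a}\Big]\\
 &=J(\wt p,\wt q)+\frac2u\,\E\big[\ip{\wt\xi}{\wt\xi-\Delta_j}\mid\cF_j\big].
\end{align*}
As $s\uparrow\tau$, the squared distance tends to $|\Delta_j|^2$. Integrating and
taking expectations, we get $\E|\wt\xi|^2-\cC_j=\int_s^\tau(\wt J+2\Gamma)$. This is
largest at $s=\tau_{j+1}$, where it equals $c_j$. The remaining claims follow from
the second identity in \eqref{eq:gamma}.\qed

\section{Proof of Proposition~\ref{prop:compare}}\label{app:compare}

Let $T,\xi,A,R$ refer to the pair $(\mu_s,\nu_s)$, evaluated at $X=X_s$. Write
$\nabla^*=\nabla^*_{\mu_s}$, $J=J(s)$ and $\rho=\tau_j/s$. Put
\[
 b=\nabla U_s(T)-\nabla V_s=\nabla^*(R-I),\qquad
 \mathcal E=5\,\kappa_j\,\mathsf k(\rho)\sqrt{J/s}.
\]

\paragraph{Step 1: pairing $b$ with the displacement.}
We show that, with $\Lambda=4\sqrt\rho$,
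\begin{equation}\label{eq:step1}
 \big|\E\ip{\wt\xi}{b}-\E\ip{\wt A-I}{\chi_\Lambda(R)-I}\big|\le\mathcal E .
\end{equation}
Fix $i\le j$, and let $\rho_i=\tau_i/s$ and $\Lambda_i=4\sqrt{\rho_i}$. Split
$b=\nabla^*D_i+b_i$, where $D_i=\chi_{\Lambda_i}(R)-I$ and
$b_i=\nabla^*\psi_{\Lambda_i}(R)$. Lemma~\ref{lem:tail}, with $\beta=1/s$, gives
\begin{equation}\label{eq:split}
 \frac{\|D_i\|}{\sqrt{\tau_i-s}}+\|b_i\|
 \le\sqrt{\frac Js}\Big(\sqrt8\,\mathsf k(\rho_i)+2\rho_i^{-1/4}\Big)
 \le5\,\mathsf k(\rho_i)\sqrt{\frac Js}.
\end{equation}
Given $\cF_i$, the law of $X$ is $\mu^{X^i}_{s|\tau_i}$. So, for any
$\cF_i$-measurable Lipschitz field $\phi$,
\[
 \E\ip{\phi(X)}{\nabla^*D_i}=\E\ip{\nabla\phi(X)}{D_i}
 +\frac{\E\ip{\phi(X)}{D_i\,(X^i-X)}}{\tau_i-s}.
\]
The increment $X^i-X$ is $\mathcal N(0,(\tau_i-s)I)$ and independent of $X$. Thus
$\|D_i(X^i-X)\|=\sqrt{\tau_i-s}\,\|D_i\|$. Together with \eqref{eq:split}, this
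yields
\begin{equation}\label{eq:pair}
 \big|\E\ip{\phi(X)}{b}-\E\ip{\nabla\phi(X)}{D_i}\big|
 \le5\,\|\phi(X)\|\,\mathsf k(\rho_i)\sqrt{J/s}.
\end{equation}
Now write $\wt\xi=(\wt\xi-\Delta_j)+\sum_{i=0}^j(\Delta_i-\Delta_{i-1})$, with
$\Delta_{-1}=0$. Apply \eqref{eq:pair} at level $j$ to the first term, whose
gradient is $\wt A-I$. Apply it at level $i$ to $\Delta_i-\Delta_{i-1}$, which is
an $\cF_i$-measurable constant field. By Lemma~\ref{lem:cost}, these terms have
norms at most $\sqrt{c_j}$ and $\sqrt{c_{i-1}}$. Since
$\mathsf k(\rho_i)\le K^{(i-j)/4}\mathsf k(\rho)$, we obtain \eqref{eq:step1}.

\paragraph{Step 2: comparing the Jacobians.}
We use convexity of the potential as in the transport proofs of functional
inequalities \cite{cordero}. Both $\wt Y$ and $T(X)$ have law $\nu_s$. Hence
\[
 0=\E\big[U_s(\wt Y)-U_s(T)\big]\ge\E\ip{\nabla U_s(T)}{\wt\xi-\xi}
 =\E\ip{\wt\xi}{\nabla V_s}+\E\ip{\wt\xi}{b}+\E\tr(R-I).
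\]
Substituting \eqref{eq:localibp} and \eqref{eq:step1} gives
\[
 \E\big[\tr(\wt A\,\chi_\Lambda(R))-d+\tr\psi_\Lambda(R)\big]
 +u^{-1}\E\ip{\wt\xi}{X^j-X}\le\mathcal E .
\]
Let $\sigma_1\le\dots\le\sigma_d$ be the eigenvalues of $\wt A$, and let
$r_1\ge\dots\ge r_d$ be those of $R$. Put $\chi_i=\chi_\Lambda(r_i)$. Since
$\chi_\Lambda$ is non-decreasing, the trace rearrangement inequality gives
$\tr(\wt A\chi_\Lambda(R))\ge\sum_i\sigma_i\chi_i$. Also
$\psi_\Lambda(r_i)=r_i-\chi_i\ge\log(r_i/\chi_i)$, because $\chi_i\ge1$ whenever
$r_i\ne\chi_i$. With $\mathcal D=\E\sum_i\omega(\sigma_i\chi_i)\ge0$, we conclude
that
\[
 \mathcal D+\E\log\det\wt A-\E_{\mu_s}\log\det A
 +u^{-1}\E\ip{\wt\xi}{X^j-X}\le\mathcal E .
\]

Now exchange the roles of $\mu$ and $\nu$, and replace each map by its inverse.
For $i\le j$, the law of $\wt Y$ given $\cF_i$ is $\nu^{Y^i}_{s|\tau_i}$. The
increment $Y^i-\wt Y$ is Gaussian and independent of $\wt Y$. The quantities $J$
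and $c_i$ are unchanged. So the argument above applies again. Dropping the
non-negative analogue of $\mathcal D$, it gives
\[
 -\E\log\det\wt A+\E_{\mu_s}\log\det A
 -u^{-1}\E\ip{\wt\xi}{Y^j-\wt Y}\le\mathcal E .
\]
When we add the last two displays, the determinants cancel, and
\begin{equation}\label{eq:master}
 \mathcal D+\Gamma(s)\le2\mathcal E .
\end{equation}

\paragraph{Step 3: moderate eigenvalues.}
Write $g(x)=m(x)^2$ with $m(x)=x^{1/2}-x^{-1/2}$. For $x,y\in[1/M,M]$ we have
$|m(x)-m(y)|\le\sqrt M\min\{|\log(x/y)|,2\}$. Since
$\min\{a^2,4\}\le4(e^a-1-a)$ for all real $a$, it follows that
\[
 g(x)\le(1+\varepsilon)g(y)+\frac{8M}{\varepsilon}\,\omega(x/y).
\]
Let $x=\bar\sigma_i$ and $y$ be the projections of $\sigma_i$ and $1/\chi_i$ onto
$[1/M,M]$. Projection preserves order and contracts logarithmic distances, so
$\omega(x/y)\le\omega(\sigma_i\chi_i)$. Also $g(y)\le g(\chi_i)\le g(r_i)$. Summing
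over $i$ and using \eqref{eq:master} and $\Gamma\ge0$, we get
\begin{equation}\label{eq:moderate}
 \E\sum_ig(\bar\sigma_i)+2\Gamma(s)
 \le(1+\varepsilon)J+\frac{8M}{\varepsilon}(\mathcal D+\Gamma(s))
 \le(1+\varepsilon)J+\frac{16M}{\varepsilon}\mathcal E .
\end{equation}

\paragraph{Step 4: extreme eigenvalues.}
We have $g(\sigma_i)-g(\bar\sigma_i)\le(\sigma_i-M)_++(\sigma_i^{-1}-M)_+$. If
$\rho<2$, both terms vanish by Caffarelli's bound. Otherwise $(\wt p,\wt q)$ is
regular with $\beta\le2/s$. Let $\Psi=\psi_{M/2}(\wt A^{-1})$. Only eigenvalues
$\sigma_i\le1/4$ contribute to $\Psi$. So Lemmas~\ref{lem:tail} and~\ref{lem:cost}
give
\[
 \E\sum_i(\sigma_i^{-1}-M)_+\le\E\tr\Psi\le\frac43\E\ip{I-\wt A}{\Psi}
 =-\frac43\E\ip{\wt\xi-\Delta_j}{\nabla^*_{\wt p}\Psi}
 \le\frac{32}3\sqrt{\frac{c_j\wt J(s)}{Ms}} .
\]
The inverse map gives the same bound for $\E\sum_i(\sigma_i-M)_+$. Adding both
bounds to \eqref{eq:moderate} completes the proof.\qed

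\section{Proof of Theorem~\ref{thm:inexact}}\label{app:inexact}

Fix $\theta$ and $j\ge0$, and let $u=u_j$ and $s=\tau_{j+1}$. Condition on $\cF_j$
and on the randomness used by the oracle so far. Then $X^{j+1}$ has law
$p=\mu^{X^j}_{s|\tau_j}$. Let $T$ and $T'$ be the Brenier maps from $p$ to
$\nu^{Y^j}_{s|\tau_j}$ and to $\nu^{\wh Y^j}_{s|\tau_j}$, with Jacobians $A$ and
$A'$. Put $D=T'-T$, $\bar D=\E_pD$ and $e=\wh Y^j-Y^j$.

Apply \eqref{eq:piola} to both maps with $\phi=D$, and subtract:
\[
 \E_p\ip{\nabla U_s(T')-\nabla U_s(T)}{D}+\frac{\E_p|D|^2-\ip{e}{\bar D}}u
 =\E_p\ip{A'^{-1}-A^{-1}}{A'-A}\le-\frac{\E_p|\nabla D|^2}K .
\]
The last step uses $A^{-1},A'^{-1}\succeq K^{-1/2}I$. The first term is
non-negative by convexity. Since $2\ip{e}{\bar D}\le|e|^2+|\bar D|^2$, we obtain
\[
 |\bar D|^2+2\Var_pD+\frac{2u}K\,\E_p|\nabla D|^2\le|e|^2 .
\]
We have $\wh Y^{j+1}-Y^{j+1}=D+e_1+e_2$. The error $e_1$ is centered, and
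$\E|e_1|^2\le2\gamma^2u\,\E_p(|\nabla D|^2+|A-I|^2)$. As $4\gamma^2\le2/K$,
\[
 \E|D+e_1|^2\le|\bar D|^2+2\Var_pD+2\E|e_1|^2\le|e|^2+4\gamma^2u\,\E_p|A-I|^2 .
\]
The same bound holds for $j=-1$, with $D=0$ and $e=0$.

Now $|A-I|^2\le\sqrt K\tr g(A)$ and $u_j=Ku_{j+1}$. By Lemma~\ref{lem:cost}, the
last term has mean at most $2\gamma^2K^{3/2}c_{j+1}$. Also $u_j\le2K^2$. Let
$d_j=\|\wh Y^j-Y^j\|$ and $d_{-1}=0$, with expectations now including $\theta$.
Then
\[
 d_{j+1}\le\big(d_j^2+2\gamma^2K^{3/2}\,\E c_{j+1}\big)^{1/2}+2K\zeta .
\]
By induction,
$d_N\le(2\gamma^2K^{3/2}\sum_{i=0}^N\E c_i)^{1/2}+2K(N+1)\zeta$. The claim follows
from $\sum_{i=0}^Nc_i\le\cC_{N+1}$.\qed

\section{Proof of Lemma~\ref{lem:iteration}}\label{app:iteration}

\paragraph{Convexity.}
Since $U$ and $\ell$ are convex with second derivatives at most $K$, the
functional $F$ is convex and $K$-smooth on $H^1(p)$. By \eqref{eq:bochner},
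$\E_p\tr((\nabla\phi)^2)\ge-K\|\phi\|^2$. Hence
$\|\nabla\phi\|^2\le2\|\Sym\nabla\phi\|^2+K\|\phi\|^2$. As $\xi$ is a critical point
of $F$, this gives
\begin{equation}\label{eq:growth}
 \frac{\|\phi\|_{H^1}^2}{4K}\le\frac{\|\phi\|^2}2+\frac{\|\Sym\nabla\phi\|^2}{2K}
 \le F(\xi+\phi)-F(\xi)\le\frac K2\|\phi\|^2_{H^1}.
\end{equation}

\paragraph{The smoothing operators.}
Let $\|v\|^2_{\mathsf H}=\E\ip{v(Z)}{\mathsf Hv(Z)}$ and $\mathsf Q=\sS\sS^*$.
Bessel's inequality gives $|\nabla\sS v|^2\le h^{-1}\Var(v(Z)\mid X)$. Therefore
$\|\sS v\|_{H^1}\le\|v\|_{\mathsf H}$.

The law of $X$ given $Z$ is $1/h$-strongly log-concave, so
\[
 \E\ip{\phi}{(I-\mathsf Q)\phi}=\E\Var(\phi(X)\mid Z)\le h\|\nabla\phi\|^2 .
\]
Since $0\preceq\mathsf Q\preceq I$, both $\mathsf Q(I-\mathsf Q)$ and
$(I-\mathsf Q)^2$ are at most $I-\mathsf Q$. It follows that
$\|\sS^*\phi\|_{\mathsf H}\le\|\phi\|_{H^1}$ and
$\|\phi-\mathsf Q\phi\|^2\le h\|\nabla\phi\|^2$.

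Differentiating the conditional density and integrating by parts, we find
\[
 \nabla\sS^*\xi=h^{-1}\Cov(\xi,X\mid Z)=\sS^*\nabla\xi-\Cov(\xi,\nabla V\mid Z).
\]
Here $|\nabla\xi|^2\le Kd$ and $|\nabla^2V|^2\le K^2d$. By the Poincar\'e
inequality, the last covariance has norm at most $hK^{3/2}d$. The operator $\sS$
commutes with $\nabla$, and $\|\nabla A\|^2\le K^3d$ by Lemma~\ref{lem:tail}. Hence
\[
 \zeta_0^2:=\|\mathsf Q\xi-\xi\|_{H^1}^2\le hKd+2hK^3d+2h^2K^3d^2\le5hK^3d^2 .
\]

\paragraph{One step.}
The function $v\mapsto F(\sS v)$ is convex and $K$-smooth for
$\|\cdot\|_{\mathsf H}$, with gradient $\mathsf H^{-1}\mathsf g(v)$. Let
$v_+=v_k-K^{-1}\mathsf H^{-1}\mathsf g(v_k)$ and $v^\circ=\sS^*\xi$. The standard
inequality for a gradient step gives
\[
 \|v_+-v^\circ\|^2_{\mathsf H}+\frac2K\big(F(\xi_{k+1})-F(\mathsf Q\xi)\big)
 \le\|v_k-v^\circ\|^2_{\mathsf H}.
\]
Let $\epsilon_k=\|\xi_k-\xi\|_{H^1}$. The two norm comparisons and
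\eqref{eq:growth} turn this into
\[
 (\epsilon_{k+1}-\zeta_0)^2+\frac{\epsilon_{k+1}^2}{2K^2}-\zeta_0^2\le\epsilon_k^2,
 \qquad\text{so}\qquad
 \Big(1+\frac1{4K^2}\Big)\epsilon_{k+1}^2\le\epsilon_k^2+4K^2\zeta_0^2 .
\]
Thus $\epsilon_k^2\le e^{-k/(8K^2)}\epsilon_0^2+16K^4\zeta_0^2$. Finally,
$\epsilon_0^2\le2\E_p|A-I|^2$ by the Poincar\'e inequality.\qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:bodies}}\label{app:main}

We first implement a $(\gamma',\zeta)$-approximate Brenier oracle for the pairs in
Algorithm~\ref{alg:inexact}. We rescale each pair to be $(1,K)$-regular.

\paragraph{Sampling primitives.}
To sample from $p$, draw from a posterior of $\mu$ and then from a Brownian
bridge; the same works for $q$. At the first stage we instead add noise to a
sample of $\mu$ or $\nu$. Such a sample is obtained by rejection from
$\mu^{0,1}$ or $\nu^{0,1}$. Two independent Gaussian observations of a point
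combine into one. Hence the law of $X$ given $Z$ is again of the form
\eqref{eq:bridge}, and we can sample from it. The formula for the posterior mean
gives an unbiased estimate of $\nabla U$ from one posterior sample of $\nu$. After
rescaling, its variance is at most $K/\tau_N$.

We also translate $q$ by $X'-Y'$, for independent samples $X'\sim p$ and
$Y'\sim q$, and undo the translation at the end. This only translates the Brenier
map, and it ensures that $\E|\xi_0|^2\le2d$.

\paragraph{The exact output.}
Take $k=\lceil8K^2\log(2/\gamma'^2)\rceil$ and $h=\zeta^2/(320K^7d^2)$. Consider
\begin{equation}\label{eq:output}
 X+\xi_k(X)-\E_p\xi_k+\xi_0 .
\end{equation}
Its difference from $T(X)$ is centered. By Lemma~\ref{lem:iteration}, this
difference has norm at most $\gamma'\|A-I\|+\zeta/2$. It can therefore be split
into two scalar multiples of itself, of norms at most $\gamma'\|A-I\|$ and
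$\zeta/2$. It remains to estimate \eqref{eq:output} with root mean square error
$\zeta/2$.

\paragraph{Nested Monte Carlo.}
The expression \eqref{eq:output} is built from the constant field $\xi_0$ by
$O(k)$ operations of three kinds:
\begin{enumerate}
\item linear combinations, and the pointwise $K$-Lipschitz maps
 $\phi\mapsto\nabla U(\mathrm{id}+\phi)$ and $M\mapsto\ell'(I+\Sym M)$;
\item the averages $\sS$, $\sS^*$, $\mathsf H^{-1}$ and $\E_p$;
\item the weighted averages $v\mapsto h^{-1/2}\E[v(Z)G^\top\mid X]$ and
 $M\mapsto h^{-1/2}\E[M(X)G\mid Z]$.
\end{enumerate}
We evaluate it recursively. Every average, including those defining $\xi_0$ and
$\nabla U$, is replaced by the mean of $n$ independent evaluations. For
$\mathsf H^{-1}$, each evaluation runs a geometric number of steps of the chain
$\sS^*\sS$, with mean $1/h$. In the weighted averages, we replace $G$ by
$G\mathbf 1\{|G|\le n^{1/4}\}$. Every intermediate field is then evaluated at a
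point whose marginal law is that of $X$ or of $Z$.

Suppose that the inputs of an operation have $L^2$ norm at most $m$, with
$m\ge1+|\xi_0|$. Suppose also that at such a point they can be estimated with root
mean square error $e$, at expected cost $t$. We claim that the output has norm at
most $Lm$, error at most $L(e+n^{-1/4}m)$ and expected cost at most $Lnt$, where
$L=\mathrm{poly}(d,K,1/h,1/\tau_N)$.

For the first kind, this follows from the Lipschitz bounds and from
$\|\nabla U(X)\|\le\sqrt{Kd}+K(|\xi_0|+2\sqrt d)$. For the second kind, the
operators are $L^2$ contractions. So the bias is at most $e$ and the variance is
at most $(m+e)^2/n$. For the third kind, recall that $G$ is independent of $X$.
The operators and their truncations therefore have norm at most $\sqrt{d/h}$.
Truncation changes the output by at most
\[
 h^{-1/2}m\,\big\|G\mathbf 1\{|G|>n^{1/4}\}\big\|\le2d\,h^{-1/2}m\,n^{-1/4},
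\]
and the variance is at most $(m+e)^2/(h\sqrt n)$. This proves the claim.

By induction, the final error is at most $L^{O(k)}n^{-1/4}(1+|\xi_0|)$, at
expected cost $(Ln)^{O(k)}$. We take $n=L^{O(k)}\zeta^{-4}$. This gives the required
oracle, at expected cost $(L/\zeta)^{O(k^2)}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $K=\exp(C\varepsilon^{-8})$ so that Theorem~\ref{thm:exact} gives
$\|Y^j-X^j\|\le(1+\varepsilon)\W$ for all $j$. Let $N$ be the least integer with
$2K^{1-N}\le\delta^2/(16d)$. Then
$\delta^2/(16dK^2)\le\tau_N\le\delta^2/(16d)$, and the output $Y$ of
Algorithm~\ref{alg:exact} satisfies $\|Y-X_0\|\le(1+\varepsilon)\W+\delta/2$.

Use the oracle with $\gamma'=\gamma/(4K)$ and $\zeta=\delta/(4K(N+1))$.
Theorem~\ref{thm:inexact} gives $\|\wh Y^N-Y^N\|\le\gamma\W+\delta/2$. We also have
$\|Y^N-Y\|\le\delta/4$. Projecting onto the unit ball does not increase the
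distance to $Y$. This proves both error bounds. There are $N+1$ oracle calls,
with $k=O(K^2\log(K/\gamma))$ and $L/\zeta=\mathrm{poly}(dK/\delta)$. This gives the
stated running time.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bodies}]
Apply Theorem~\ref{thm:main} with $\gamma=\varepsilon$. Since $\|Y-X_0\|\ge\W$, the
number $\|\wh Y-X_0\|$ is within $2\varepsilon\W+2\delta$ of $\W$. As
$|\wh Y-X_0|\le2$, the mean of $|\wh Y-X_0|^2$ over $O(\delta^{-4})$ independent runs
is within $\delta^2$ of its expectation with probability at least $0.95$. Return
its square root, and rescale $\varepsilon$ and $\delta$ by constants. By Markov's
inequality, stopping the computation at $20$ times the bound on its expected
cost adds at most $0.05$ to the failure probability.

For convex bodies, we simulate the posterior sampler. Every query $(z,s)$ has
$s\ge\tau_N$. Its center $z$ is a convex combination of points $X^j$, $\wh Y^j$,
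samples of $Z$, and arguments of $\nabla U$, all in the original coordinates. The
second moments of these points are bounded by Theorem~\ref{thm:inexact} and the
Monte Carlo analysis above. By Markov's inequality, with probability at least
$0.95$ the number of queries and all the norms $|z|$ are at most some
$H=(d/\delta)^{\exp(C\varepsilon^{-8})}$. We stop if this fails.

The log-density of a queried posterior varies by at most $2(H+1)/s$ over the
body. By \cite{lv}, such a log-concave density can be sampled within total
variation distance $\eta$, from membership queries, in time polynomial in $d$,
$1/r$, $H/s$ and $1/\eta$. Taking $\eta=1/(20H)$ changes the success probability
by at most $0.05$.
\end{proof}

\end{document}
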